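\documentclass[a4paper,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{gp}{The global geometry problem}
\newtheorem*{theo}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\der}{{\rm d}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title{Generalized hexagons from ordinary differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The second jet space of the equation $y'''=0$ compactifies to the flag
manifold of $Sp(4,\R)$. We show that every function whose second derivative
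is an increasing homeomorphism of the line, regarded as a closed curve in this
manifold, defines a compact connected generalized hexagon. Equivalently, a
hexagon is defined by every Monge equation $z'=F(y'')$ with $F$ of class $C^1$,
strictly convex and superlinear. It is Moufang only when $F$ is quadratic. To
our knowledge these are the first compact connected hexagons which do not come
from a Lie group of type $G_2$. We determine all isomorphisms between them, and
find that their moduli depend on an arbitrary function of one variable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

M.~Godli\'nski and P.~Nurowski \cite{GN} ask which local geometric structures
are defined by a differential equation. We study a global form of their
question.

\begin{gp}
Find the compact incidence geometries defined by differential equations which
are not flat. In particular, is there a compact connected generalized hexagon
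other than those of the Lie groups of type $G_2$?
\end{gp}

A \emph{generalized $n$-gon}, $n\geq3$, is a bipartite graph of diameter $n$
and girth $2n$ in which every vertex has at least three neighbours
\cite{Tits,VM}. Its two kinds of vertices are called points and lines. It is
\emph{compact} if the points and the lines form compact Hausdorff spaces and
incidence is a closed relation \cite{BS,GVM}. The classical examples are the
buildings of simple Lie groups of rank two. They have the Moufang property,
which implies that the automorphism group is transitive on points. N.~Knarr
\cite{Kn} and L.~Kramer \cite{Kr} proved that a compact connected $n$-gon of
finite dimension has $n=3$, $4$ or $6$.

Each of the three values belongs to a classical equation. The solutions of
$y''=0$ are the lines of the real projective plane. For $y'''=0$ one has the
double fibration
\[
 J^1\longleftarrow J^2\longrightarrow \mathcal S
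\]
of the second jet space over the first jet space and the solution space. It
carries a contact projective geometry on one side and the Lorentzian conformal
geometry of K.~W\"unschmann and S.-S.~Chern on the other \cite{Ch,GN}. Its
compactification is the quadrangle of $Sp(4,\R)$. The hexagon of the split
group $G_2$ arises in the same way from the Monge equation $z'=(y'')^2$ of
D.~Hilbert and E.~Cartan \cite{Ca,Nu}.

In the first two cases the flat model can be deformed. Non-classical compact
connected planes go back to D.~Hilbert and F.~R.~Moulton and have an extensive
theory \cite{Sal}. Non-classical quadrangles are also plentiful \cite{Sch}. For
instance, a linear third-order equation defines a translation invariant field
of cones on its solution space, see \cite[section 3.7]{GN} for constant
coefficients. If the cone lies over an oval, a construction of J.~Tits
\cite{De} completes this geometry to a quadrangle. It is Moufang when the oval
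is a conic, that is when the W\"unschmann invariant vanishes.

For hexagons the known results point to rigidity. Compact connected hexagons
with a flag-transitive automorphism group are classical \cite{GKK}, and so are
hexagons which are algebraic over an algebraically closed field \cite{KT}.
Isoparametric hypersurfaces with six simple principal curvatures are
homogeneous \cite{DN}. Non-Moufang hexagons can be obtained by free
constructions, but these do not provide a compact connected topology. As far as
we know, the only compact connected hexagons in the literature are the real and
complex split Cayley hexagons and their duals; see \cite{Kr} and
\cite[chapter 9]{VM} for the general theory. We construct an
infinite-dimensional family of others.

\subsection{Results of the paper}
Let $\varphi$ be an increasing homeomorphism of $\R$ with $\varphi(0)=0$. No
differentiability is assumed. The second jet of a function $f$ with
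$f''=\varphi$ closes up to a curve $\C_\varphi$ in the compactified space $J^2$
of the equation $y'''=0$. From this curve we build a graph $\Gamma_\varphi$.

\subsubsection*{Existence}
Sections \ref{s.hex} and \ref{s.top} prove the following.

\begin{theo}[Theorems \ref{t.hex} and \ref{t.top}]
For every $\varphi$ the graph $\Gamma_\varphi$ is a compact connected
generalized hexagon. Its point rows and line pencils are circles.
\end{theo}

The hexagon completes a geometry which is easy to describe (proposition
\ref{p.monge}). Let $F'=\varphi^{-1}$. The elements of one kind are the points
of the space $\R^5$ with coordinates $(x,y,y',y'',z)$. Those of the other kind
are the lines parallel to the $y''$-axis and the solutions of
\[
 z'=F(y''),\qquad \big(F'(y'')\big)''=0 .
\]

\subsubsection*{Equivalence}
Section \ref{s.iso} solves the equivalence problem for these hexagons.

\begin{theo}[Theorem \ref{t.iso}]
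The hexagon $\Gamma_\varphi$ is Moufang if and only if $\varphi$ is linear. Two
hexagons $\Gamma_\varphi$ and $\Gamma_\psi$ are isomorphic if and only if a
conformally symplectic map, that is a contact symmetry of $y'''=0$, carries
$\C_\varphi$ to $\C_\psi$.
\end{theo}

An isomorphism class therefore contains at most a four-parameter family of
functions $\varphi$. The equations $z'=|y''|^k$, $k>1$, give pairwise
non-isomorphic hexagons. Every Hitchin representation of a surface group in
$PSp(4,\R)$ gives a hexagon too, which is Moufang only in the Fuchsian case.

\medskip
The shape of the construction is not new. The description of the classical
hexagon by cosets in a Heisenberg group, attached to a twisted cubic, is due to
W.~Kantor \cite{Ka} and to L.~Bader and G.~Lunardon \cite{BL}. The local
relation between Monge equations and Legendrian curves in $\R P^3$ is also
known \cite{DZ,IKTY}, and counting sign changes of splines is a standard
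device. What we add is the proof that the hexagon axioms hold for every convex
Legendrian curve, the construction of the compact topology, and the
classification. We do not claim that the new hexagons are smooth at infinity,
and we say nothing about hexagons with two-dimensional point rows.

\subsection{Notation}
Throughout, $C=\R\cup\{\infty\}$ is a circle and $V=\R^2\oplus\R^2$ has the
symplectic form
\[
 \omega\big((\alpha,\beta),(\alpha',\beta')\big)=\alpha\cdot\beta'-\alpha'\cdot\beta .
\]
A \emph{flag} is a chain $V_1\subset V_2\subset V_3$ with $V_2$ Lagrangian,
$\dim V_1=1$ and $V_3=V_1^\perp$. We use the column vectors $a(t)=(1,t)$ and
$n(t)=(-t,1)$, so that $n(u)\cdot a(t)=t-u$. The \emph{area} of a sequence of
vectors is
\[
 S(v_1,\dots,v_m)=\sum_{i<j}\omega(v_i,v_j).
\]
It changes sign when the order is reversed. If $\sum v_j=0$, it is invariant
under cyclic permutations. The Heisenberg group $H=V\times\R$ has the product
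\[
 (v,\zeta)(v',\zeta')=\big(v+v',\ \zeta+\zeta'+\tfrac12\omega(v,v')\big)
\]
and the identity $e$. We identify $v\in V$ with $(v,0)$, so that
$v_1\cdots v_m=(\sum v_j,\frac12S(v_1,\dots,v_m))$.

In a graph, $d$ is the distance and a \emph{path} is a walk which never
immediately retraces an edge. If the girth is at least $12$, a path of length
$5$ is the only walk of length at most $5$ between its ends.

\section{Towards hexagons: convex curves}\label{s.curves}

\subsection{Curves in $J^2$}
A symmetric $2\times2$ matrix $M$ determines the solution
$y=\frac12a(x)\cdot Ma(x)$ of $y'''=0$ and the Lagrangian plane
$\{(\alpha,M\alpha)\}$. The conformal metric of the solution space is
$\det\der M$. A point of $J^2$ is a pair $(x,M)$. It singles out in this plane
the line spanned by
\[
 \big(a(x),Ma(x)\big)=(1,\ x,\ 2y-xy',\ y').
\]
Thus $J^2$ is an open dense subset of the manifold of flags.

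\begin{definition}
Let $\varphi$ be an increasing homeomorphism of $\R$ fixing $0$. For $t\in\R$
put
\[
 M(t)=\int_0^t n(u)n(u)^T\,\der\varphi(u),\qquad
 \gamma(t)=\big(a(t),M(t)a(t)\big).
\]
The \emph{convex curve} $\C_\varphi$ consists of the flags $V_k(t)$, $t\in C$,
given by
\begin{align*}
 V_1(t)&=\R\gamma(t), & V_2(t)&=\{(\alpha,M(t)\alpha)\},\\
 V_1(\infty)&=0\oplus\R(1,0), & V_2(\infty)&=0\oplus\R^2 .
\end{align*}
An \emph{equivalence} is a linear map which multiplies $\omega$ by a nonzero
constant and carries one convex curve onto another.
\end{definition}

Here $M_{22}=\varphi$, and $\C_\varphi$ is the second jet of
$f(t)=\frac12\int_0^t(t-u)^2\der\varphi(u)$. For $t\neq0$ the matrix $M(t)$ is
definite. Since $\varphi$ is unbounded at both ends, $|\alpha\cdot M(t)\alpha|$
increases to infinity for every $\alpha\ne0$ as $t\to\pm\infty$. By compactness
of the unit circle, $M(t)^{-1}\to0$.

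For the affine function $l(u)=n(u)\cdot\alpha$ we write
$[l]_t=(\alpha,M(t)\alpha)\in V_2(t)$. Then
\begin{equation}\label{e.pair}
 \omega\big([l]_s,[l']_t\big)=\int_s^t l\,l'\,\der\varphi .
\end{equation}
We have $\gamma(t)=[t-u]_t$. The curve $\gamma$ is of class $C^1$, with
$\gamma'(t)=[1]_t$. For $s<t$,
\begin{equation}\label{e.k}
 -(t-s)^2\big(\varphi(t)-\varphi(s)\big)\ \leq\
 \omega\big(\gamma(s),\gamma(t)\big)\ <\ 0 .
\end{equation}

\subsection{Changes of chart}
The parameter $\infty$ plays no distinguished role.

\begin{lemma}\label{l.chart}\hfill
\begin{itemize}
\item[i)] An equivalence $\C_\varphi\to\C_\psi$ which fixes $\infty$ acts by
$t\mapsto c_1t+c_2$, and
\begin{equation}\label{e.aff}
 \psi(c_1t+c_2)=c_3\varphi(t)+c_4
\end{equation}
with constants $c_i$, $c_1c_3>0$. Conversely, every such identity comes from an
equivalence.
\item[ii)] For every $t_0\in C$ there is an equivalence of $\C_\varphi$ with
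some $\C_\psi$ which induces an orientation preserving homeomorphism of $C$ and
sends $t_0$ to $\infty$.
\item[iii)] The linear functions $\varphi$ form one equivalence class.
\end{itemize}
\end{lemma}

\begin{proof}
i) The conformally symplectic maps fixing the flag at $\infty$ are
\[
 (\alpha,\beta)\mapsto\big(B\alpha,\ \lambda (B^T)^{-1}(\beta+Q\alpha)\big),
\]
with $Q$ symmetric and $B$ preserving the line $\alpha_1=0$. They act affinely
on $t$ and on $M_{22}$, which gives \eqref{e.aff}. Conversely, choose $B$ with
$Ba(t)=a(c_1t+c_2)$ and put $\lambda=c_1^2c_3$. Since
$B^Tn(c_1t+c_2)=c_1n(t)$, the map transforms $\der M$ correctly, and $Q$
adjusts the constant of integration.

ii) By i) we may assume $t_0=0$. For $t\neq0$ write
\[
 M(t)a(t)=\int_0^t(t-u)\,n(u)\,\der\varphi(u)=m(t)\,n(b(t)),
\]
where $m(t)>0$ is the mass and $b(t)$ is the barycentre of the measure
$|t-u|\,\der\varphi(u)$ on the interval between $0$ and $t$. Differentiation
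gives $b'=\det M/m^2>0$. Clearly $b\to0$ as $t\to0$. Also $b\to\pm\infty$ as
$t\to\pm\infty$, because $\der\varphi$ has infinite mass at both ends. So
$\tilde t=-1/b(t)$ defines an orientation preserving homeomorphism of $C$ which
exchanges $0$ and $\infty$.

The symplectic map $(\alpha,\beta)\mapsto(\beta,-\alpha)$ exchanges the flags
at $0$ and $\infty$. It sends any other flag of $\C_\varphi$ to the point
$(\tilde t,\widetilde M)$ of $J^2$, where $\widetilde M=-M(t)^{-1}$. The vector
$M(t)^{-1}n(t)$ is orthogonal to $M(t)a(t)$. Hence it equals
$\kappa(t)n(\tilde t)$, with $\kappa$ continuous and nowhere zero. Therefore
\begin{equation}\label{e.kappa}
 \der\widetilde M=M^{-1}(\der M)M^{-1}=n(\tilde t)n(\tilde t)^T\der\psi,
 \qquad \der\psi=\kappa^2\der\varphi,
\end{equation}
where $\psi(\tilde t)=\widetilde M_{22}$. Now $\widetilde M\to0$ as
$\tilde t\to0$, and $|\psi(\tilde t)|\geq1/|\varphi(t)|\to\infty$ as $t\to0$.
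So $\psi$ is an increasing homeomorphism fixing $0$, and the image curve is
$\C_\psi$.

iii) By i), all linear functions are equivalent, and every equivalence is
composed of maps as in i) and the map used in ii). For $\varphi(t)=t$ the
latter gives $\tilde t=-3/t$ and $\psi=-4/t=\frac43\tilde t$.
\end{proof}

In particular the flags depend continuously on $t\in C$, and any finite set of
parameters may be assumed to lie in $\R$. We use this without further mention.

\subsection{The pentagon inequality}
Let $t_1<\dots<t_m$ and $v_j=[l_j]_{t_j}$. Put
\[
 l=\sum_j l_j,\qquad \chi(u)=\sum_{t_j<u}l_j(u).
\]
From \eqref{e.pair} we get, for every affine function $l'$,
\begin{align}
 \omega\Big(\sum_j v_j,\ [l']_{t_m}\Big)&=\int_{t_1}^{t_m}\chi\, l'\,\der\varphi,\label{e.sum}\\
 S(v_1,\dots,v_m)&=\int_{t_1}^{t_m}\chi\,(l-\chi)\,\der\varphi .\label{e.area}
\end{align}
If $v_j=c_j\gamma(t_j)$, then $\chi$ is continuous at $t_j$ and its slope jumps
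there by $-c_j$. By \eqref{e.k}, two such vectors $v_i,v_j$ with $i<j$ have
$\omega(v_i,v_j)>0$ when the jumps have opposite signs, and
$\omega(v_i,v_j)<0$ when they have the same sign. Finally, reordering the
vectors subtracts $2\omega(v_i,v_j)$ from the area for each pair $i<j$ that is
inverted.

\begin{lemma}\label{l.pent}
Let $t_1,\dots,t_m\in C$ be distinct, let $w_j\in\{1,2\}$, and let
$v_j\in V_{w_j}(t_j)$ be vectors, not all zero, with $\sum v_j=0$. Then
$\sum w_j\geq5$. If $\sum w_j=5$, then the area of these vectors is nonzero in
whatever order they are taken.
\end{lemma}

\begin{proof}
Assume $t_1<\dots<t_m$. We have $l=0$, so $\chi$ is a nonzero function
supported in $[t_1,t_m]$. By \eqref{e.sum} it is orthogonal to all affine
functions. It must change sign at least twice, since otherwise some $\chi l'$
would be nonnegative and not identically zero.

List the values of $\chi$ at the points $t_j$, taking both one-sided limits
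when $w_j=2$. The list has $\sum w_j$ entries, of which the first and the last
are zero, and $\chi$ is affine between the points $t_j$. Hence
$\sum w_j\geq5$. In the case of equality the three middle entries are nonzero
and alternate in sign.

Suppose that $\sum w_j=5$. In increasing order the area is
\[
 S_0=-\int\chi^2\,\der\varphi<0 .
\]
It is enough to examine the other orders up to rotation and reversal. For
$m=3$ there are none.

For $m=4$ choose the chart so that $w_4=2$. The jumps of the slope at
$t_1,t_2,t_3$ alternate, so $\omega(v_1,v_2)>0$ and $\omega(v_2,v_3)>0$. The
remaining orders are $2134$ and $1324$, and both have area less than $S_0$.

For $m=5$ all five jumps alternate. With indices modulo $5$ this says that
\[
 \omega(v_j,v_{j+1})>0,\qquad \omega(v_j,v_{j+2})<0 .
\]
These inequalities and $S_0$ are unchanged by a cyclic shift of the labels. Up
to such shifts, the eleven remaining orders are $21345$ (five of them), $21435$
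(five) and $13524$ (one). Writing $\omega_{ij}=\omega(v_i,v_j)$, their areas
are
\[
 S_0-2\omega_{12},\qquad S_0-2\omega_{12}-2\omega_{34},\qquad
 S_0-2\omega_{23}-2\omega_{45}-2\omega_{25}.
\]
Since $\omega_{25}=-\omega_{52}>0$, all three are less than $S_0$.
\end{proof}

Thus sums $V_{w_1}(t_1)+\dots+V_{w_m}(t_m)$ with distinct $t_j$, $w_j\leq2$ and
$\sum w_j\leq4$ are direct.

\subsection{Secants}
For $s\neq t$ let $V(s,t)=V_1(s)\oplus V_1(t)$. If $v=v_s+v_t$ in this sum, let
$\sigma(s,t,v)$ be the product $v_sv_t\in H$. For $s=t$ put $V(t,t)=V_2(t)$ and
$\sigma(t,t,v)=v$.

\begin{lemma}\label{l.sec}
The planes $V(s,t)$ form a continuous vector bundle over $C\times C$, and
$\sigma$ is continuous on it.
\end{lemma}

\begin{proof}
The vectors $\gamma(s)$ and $\delta=(\gamma(t)-\gamma(s))/(t-s)$, with
$\delta=\gamma'(t)$ for $s=t$, form a continuous frame. For
$v=c\gamma(s)+c'\delta$ we have
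\[
 \omega(v_s,v_t)=\big(cc'(t-s)-c'^2\big)\,
 \frac{\omega(\gamma(s),\gamma(t))}{(t-s)^2}.
\]
By \eqref{e.k} this tends to zero on the diagonal.
\end{proof}

\section{The hexagon of a convex curve}\label{s.hex}

\subsection{The graph $\Gamma_\varphi$}
Each $t\in C$ determines a chain of subgroups of $H$:
\begin{gather*}
 A_0(t)=\{e\},\qquad A_1(t)=V_1(t),\qquad A_2(t)=V_2(t),\\
 A_3(t)=V_2(t)\times\R,\qquad A_4(t)=V_3(t)\times\R,\qquad A_5(t)=H .
\end{gather*}
The group $A_k(t)$ has dimension $k$ and is normal in the next one. The graph
$\Gamma_\varphi$ has the following vertices.
\begin{itemize}
\item[i)] At \emph{level} $0$, the elements of $H$.
\item[ii)] At level $k=1,\dots,5$, the cosets $gA_k(t)$, each labelled by its
\emph{direction} $t\in C$. In particular there is one vertex $A_5(t)$ for each
$t$.
\item[iii)] At level $6$, a single vertex $o$.
\end{itemize}
The edges are those of the chains
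\[
 g,\ gA_1(t),\ gA_2(t),\ gA_3(t),\ gA_4(t),\ A_5(t),\ o .
\]
Vertices of even level are points, and those of odd level are lines. The group
$H$ acts by left translations. An equivalence $T$ with multiplier $\lambda$
acts on $H$ by $(v,\zeta)\mapsto(Tv,\lambda\zeta)$ and induces an isomorphism
of the graphs. The scalar maps give the \emph{dilations}.

\begin{theorem}\label{t.hex}
The graph $\Gamma_\varphi$ is a generalized hexagon.
\end{theorem}

A vertex of level $1,\dots,5$ has exactly one neighbour of higher level. A path
which has started to descend must therefore go on descending until it reaches
$H$. So a path between elements of $H$ which avoids $o$ is a sequence of
\emph{steps}. A step of \emph{weight} $w$ and direction $t$ climbs to level $w$
and comes back. It has length $2w$ and multiplies on the right by an element of
$A_w(t)\setminus A_{w-1}(t)$. Consecutive steps have different directions.

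\subsection{Limits of short paths}
By a \emph{family} we mean a collection indexed by a set with an ultrafilter.
We usually omit the index, and assertions about a family are meant to hold for
almost all indices. A family in $C$ always has a limit. A family in $V$ or $H$
is \emph{bounded} if it stays in a compact set, and then it has a limit too.

\begin{lemma}\label{l.lim}
Let $g$ be a bounded family in $H$, joined to $e$ by a family of paths.
\begin{itemize}
\item[i)] If the paths have length at most $6$ and the directions of all their
steps tend to $t$, then $\lim g\in A_3(t)$.
\item[ii)] Suppose that the paths have length $2k$, where $k=2$ or $3$, and that
none of their interior vertices is a bounded family in $H$. Then the first and
the last direction have the same limit $t$, and $\lim g\in A_k(t)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $g=(v,\zeta)$.

i) We must show that $\lim v\in V_2(t)$. This follows from lemma \ref{l.sec} if
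$v$ lies in a plane $V(r,s)$ with $r,s\to t$. The remaining paths have two or
three steps, of total weight three and with distinct directions. Arrange their
vectors in increasing order of direction and use \eqref{e.sum} and
\eqref{e.area}. The function $l$ is bounded, since it is given by the first two
coordinates of $v$. The $\der\varphi$-measure of $[t_1,t_m]$ tends to zero.

Suppose that $\lim v\notin V_2(t)=V_2(t)^\perp$. Then \eqref{e.sum} has a
nonzero limit for some fixed $l'$. By the Cauchy--Schwarz inequality
$\int_{t_1}^{t_m}\chi^2\der\varphi\to\infty$, so the area $S_0$ in increasing
order tends to $-\infty$. For $m=2$ we have $2\zeta=\pm S_0$, a contradiction.

For $m=3$ we have $\chi(t_1)=0$ and $\chi(t_3)=l(t_3)$, so
$|\chi(t_2)|\to\infty$. The slopes of $\chi$ on $[t_1,t_2]$ and $[t_2,t_3]$ are
then unbounded and of opposite signs, while outside $[t_1,t_3]$ its slope is
bounded. So the three jumps alternate, and $\omega(v_1,v_2)$ and
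$\omega(v_2,v_3)$ are positive. Up to sign, $2\zeta$ is one of
\[
 S_0,\qquad S_0-2\omega(v_1,v_2),\qquad S_0-2\omega(v_2,v_3).
\]
Again $\zeta$ is unbounded, a contradiction.

ii) For a single step there is nothing to prove. Suppose that $g=v_1v_2$
consists of two steps. Then $v_1$ is unbounded and $v_1+v_2$ is bounded. Planes
$V_2$ with distinct parameters are transversal, so the two directions have the
same limit. We conclude by lemma \ref{l.sec} for $k=2$ and by i) for $k=3$.

Now let $g=v_1v_2v_3$, with directions tending to $r_1,r_2,r_3$. The vectors
$v_1$ and $v_3$ are unbounded. If $r_3\notin\{r_1,r_2\}$, then the sum
$V(r_1,r_2)+V_1(r_3)$ is direct and $v_3$ is bounded. Hence
$r_3\in\{r_1,r_2\}$, and similarly $r_1\in\{r_2,r_3\}$. It follows that
$r_1=r_3$; call this limit $t$. If $r_2=t$ we apply i).

If $r_2\neq t$, then $v_2$ and $v_1+v_3$ are bounded, and so is
$\omega(v_1,v_3)$ by lemma \ref{l.sec}. The identity
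\[
 2\zeta=2\omega(v_1,v_2)+\omega(v_2,v_1+v_3)+\omega(v_1,v_3)
\]
shows that $\omega(v_1,v_2)$ is bounded. As $v_1$ is unbounded and
$\omega(\gamma(t),\gamma(r_2))\neq0$, we get $v_2\to0$. So
$\lim v=\lim(v_1+v_3)\in V_2(t)$.
\end{proof}

\subsection{Proof of theorem \ref{t.hex}}
Every vertex has infinitely many neighbours. It suffices to show that there are
no cycles of length at most $10$, and that the distance from any point to any
line is at most $5$.

\step{Step 1. There are no short cycles.}
The lowest vertex of a cycle lies in $H$. A cycle of length at most $10$
therefore avoids $o$. It consists of $m\geq2$ steps of total weight at most
$5$, whose product is $e$. Cyclically consecutive steps have different
directions.

The weights $(4,1)$ are impossible, because $V_1(s)\not\subset V_3(t)$ for
$s\neq t$ by \eqref{e.k}. If some step has weight $3$, then $m\leq3$ and the
directions are distinct. Projection to $V$ gives a nontrivial relation of total
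weight at most $4$, against lemma \ref{l.pent}. So all weights are $1$ or $2$,
and the steps are nonzero vectors with zero sum and zero area.

By lemma \ref{l.pent} some direction is repeated. Collect the vectors by
direction. This gives a relation of total weight at most $4$, so each group has
zero sum. Hence every direction occurs at least twice, and a step of weight $2$
shares its direction with another step of weight $2$. As there are at least two
directions, the only possibility is a sequence $(v,v',-v,-v')$ of four steps of
weight $1$. Its area is $2\omega(v,v')\neq0$, a contradiction.

\step{Step 2. The elementary distances.}
Consider a point of level $j$ and a line of level $k$. If $j+k\geq7$, there is
a walk of length $12-j-k\leq5$ through $o$.

Let $j+k=5$. If $j=0$, or if the directions agree, we go through $A_5(t)$. If
the directions $t,s$ differ, then $H=A_j(t)A_k(s)$. So the two cosets meet, and
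we go through a common element.

For the other cases we need the formula
\begin{equation}\label{e.trt}
 (u-u')\,v_r\,u'=\big(u+v_r,\ \tfrac12\omega(u,v_r)+\omega(v_r,u')\big),
\end{equation}
valid for $u\in V_2(t)$, $u'\in V_1(t)$ and $v_r\in V_1(r)$. If $r\ne t$ and
$v_r\neq0$, the last coordinate takes all real values as $u'$ varies. Every
vector outside $V_3(t)$ is of the form $u+v_r$, as one sees in a chart with
$t=\infty$. Hence
\begin{equation}\label{e.dec}
 g\notin A_4(t)\quad\Longrightarrow\quad
 g\in A_2(t)\,\big(A_1(r)\setminus\{e\}\big)\,A_1(t)\quad\text{for some }r\neq t .
\end{equation}
Now take the point $A_j(t)$ and the line $gA_k(t)$, with $j+k=3$. If
$g\in A_4(t)$, we go through $A_4(t)$. Otherwise \eqref{e.dec} shows that a step
of weight $1$ leads from one coset to the other. Both walks have length $5$.

Up to translation, two cases remain.

\step{Step 3. The point $A_2(t)$ and the line $gA_1(s)$, $s\neq t$.}
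Let $g=(v,\zeta)$. If $v\in V_2(t)+V_1(s)$, the line meets $A_3(t)$, which
gives a walk of length $5$. Suppose not. For $r\neq t$ write $v=u+v'$ according
to $V=V_2(t)\oplus V(r,s)$, and put
\[
 g(r)=u\,\sigma(r,s,v')=(v,\zeta(r)).
\]
Since $v'\notin V_1(s)$, there is a path of length $5$ from $A_2(t)$ to
$g(r)A_1(s)$ which descends to $u$ and leaves it in the direction $r$. By step
1, $g(r)$ determines $r$. So $\zeta(r)$ is a continuous injective function on
$C\setminus\{t\}\cong\R$. It is enough to show that $|\zeta(r)|\to\infty$ as
$r\to t$, for then $\zeta(r)=\zeta$ for some $r$.

Suppose that $g(r)=u\,v_r\,v_s$ is bounded along a family $r\to t$. If $v_s$ is
bounded, lemma \ref{l.lim} i) applied to $uv_r$ gives
$v\in V_2(t)+V_1(s)$, which was excluded. If $v_s$ is unbounded, we dilate by
$1/|v_s|$. The image of $uv_r$ tends to a unit vector of $V_1(s)$, and this
contradicts the same lemma.

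\step{Step 4. The line $A_1(t)$ and the point $g=(v,\zeta)$.}
If $v\in V_2(t)$, we go through $A_3(t)$. If $v\in V(t,r)\setminus V_1(t)$ with
$r\neq t$, then $g\in A_1(t)A_1(r)A_1(t)$ by \eqref{e.trt}. So we may assume
that $v$ lies in none of the planes $V(t,r)$, $r\in C$.

For $r\neq t$ and $r'\in C$ consider the hyperplane
\[
 W(r,r')=\begin{cases} V(t,r')\oplus V_1(r)& \text{if } r'\neq r,\\
 V_1(t)\oplus V(r',r)&\text{if } r'\neq t.\end{cases}
\]
It depends continuously on $(r,r')$ and contains $V(t,r)$. By lemma
\ref{l.pent} the map $r'\mapsto W(r,r')$ is injective. It is therefore a
bijection from $C$ to the circle of hyperplanes containing $V(t,r)$. So there
is exactly one $r'$ with $v\in W(r,r')$, and by compactness it depends
continuously on $r$.

Let $v_r$ and $v_t$ be the components of $v$ in the line summands of the two
decompositions, and define
\[
 g(r)=(v,\zeta(r))=\begin{cases}\sigma(t,r',v-v_r)\,v_r&\text{if } r'\neq r,\\
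 v_t\,\sigma(r',r,v-v_t)&\text{if } r'\neq t.\end{cases}
\]
The two formulae agree when both apply, so $\zeta(r)$ is continuous. By the
assumption on $v$, they describe a path of length $5$ from $A_1(t)$ to $g(r)$
whose last direction is $r$. So $\zeta(r)$ is injective.

Suppose that $g(r)$ is bounded along a family $r\to t$. If $v_t$ or $v_r$ is
defined and bounded, then $v\in V(t,\lim r')$. Otherwise lemma \ref{l.lim} ii)
applies to the corresponding path of length $6$ from $e$ to $g(r)$, and gives
$v\in V_2(t)$. Both conclusions were excluded. As in step 3, $\zeta(r)$ takes
every real value. This proves theorem \ref{t.hex}. \qed

\subsection{The Monge equation}
Let $F(q)=\int_0^q\varphi^{-1}$. Up to an affine term, this is an arbitrary
strictly convex $C^1$ function with $F(q)/|q|\to\infty$ as $|q|\to\infty$.

\begin{proposition}\label{p.monge}
The lines of level $1$ with direction $t\in\R$ have coordinates
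$(x,y,p,q,z)\in\R^5$ in which their pencils are the lines parallel to the
$q$-axis and the solutions of
\[
 y'=p,\qquad p'=q,\qquad z'=F(q),\qquad (F'(q))''=0 .
\]
\end{proposition}

\begin{proof}
Such a line contains exactly one element $(v,\zeta)$ with $v$ of the form
$(0,x,-z,p)$. Put $y=\frac12xp-\zeta$ and $q=\varphi(t)$. Then $F'(q)=t$ and
$\gamma'(t)=(0,1,-F(q),q)$.

If $c$ is the first coordinate of $g\in H$, the line $gA_1(t)$ is represented
by $g\cdot(-c\gamma(t))$. For $c=0$ only $q$ varies with $t$. For $c\neq0$ we
have $\der x=-c\,\der t$, $\der v=\gamma'(t)\,\der x$ and
$\der\zeta=\frac12\omega(v,\der v)$. These are the first three equations, with
$F'(q)$ a non-constant affine function of $x$. The cosets of $A_2(t)$ give in
the same way the solutions with $q$ constant. The remaining coordinates of $g$
supply all constants of integration.
\end{proof}

\section{The compact topology}\label{s.top}

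\subsection{Limits of vertices}
We call the set of neighbours of a vertex its \emph{panel}.

\begin{theorem}\label{t.top}
The points and the lines of $\Gamma_\varphi$ carry compact connected Hausdorff
topologies in which incidence is closed and every panel is a circle.
\end{theorem}

The topology is obtained by prescribing limits. The \emph{depth} of a family
$\xi$ of vertices is the least $k$ such that $d(h,\xi)=k$ for some bounded
family $h$ in $H$. It is at most $6$. For depth $0$ let $\lim\xi$ be the limit
in $H$, and for depth $6$ let $\lim\xi=o$. For depth $k=1,\dots,5$ choose such
an $h$, let $t$ be the direction of the first line on the shortest path from
$h$ to $\xi$, and put
\begin{equation}\label{e.limit}
 \lim\xi=(\lim h)\,A_k(\lim t).
\end{equation}
The vertices of this path have depths $0,1,\dots,k$. The main task is to show
that \eqref{e.limit} does not depend on $h$.

We use invariance of domain, together with the following consequence of degree
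theory.
\begin{itemize}
\item[($*$)] Let $\Phi$ be a continuous injection of a closed ball in $\R^5$
into $H$, and let $\Phi_\nu$ be continuous maps which tend to $\Phi$ uniformly.
If $g_\nu$ tends to the image of the centre, then $g_\nu$ lies in the image of
$\Phi_\nu$ for almost all $\nu$.
\end{itemize}

\subsection{Proof of theorem \ref{t.top}}\hfill

\step{Step 1. The limit is well defined for $k\leq3$.}
For $k=1$ this is clear. Let $k=2$ or $3$, and take two shortest paths, from
$h$ and from $h'$. If they reach $\xi$ through the same neighbour, we use the
case $k-1$. Otherwise they form a path of length $2k$ from $h$ to $h'$ with no
interior vertex of depth $0$, and we use lemma \ref{l.lim} ii).

\step{Step 2. Approximation of cosets.}
Let $\eta=(\eta_\nu)$ have depth $j=2$ or $3$ and limit $x=h_0A_j(t)$. We claim
that for every compact $K\subset x$ there are continuous maps
$\iota_\nu\colon K\to H$ which tend uniformly to the inclusion and whose values
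are at distance $j$ from $\eta_\nu$.

First note that, for a fixed vertex $y$ at distance at most $j$ from $H$ and of
the same parity as $j$, the set
\[
 B(y)=\{g\in H:\ d(g,y)\leq j\}
\]
is closed, and is a topological $j$-manifold near each $g$ with $d(g,y)=j$.
Indeed, up to translation it is one of the following: the group $A_j(r)$; the
cone $\bigcup_rA_1(r)$, for $j=2$ and $y=e$; or the set of all
$\sigma(r,r',v)$ with $r$ fixed, for $j=3$ and $y=A_1(r)$. In the last case the
parametrization by $(r',v)$ is continuous and proper, and it is injective where
$v\notin V_1(r)$.

Fix $s\neq t$. Each coset $gA_{5-j}(s)$ meets $x$ in exactly one point
$\pi(g)$, and $\pi\colon H\to x$ is a continuous retraction. We may take $K$ to
be a closed ball in $x\cong\R^j$ whose interior contains the limit of the
family $h$ in \eqref{e.limit}. Let $N$ be a compact neighbourhood of $K$ in
$H$.

By step 1, every family of points of $B(\eta_\nu)\cap N$ is at distance exactly
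$j$ from $\eta_\nu$, has its limit in $x$, and has first direction tending to
$t$. Since this holds for every choice of such points, it holds uniformly. In
particular the first direction differs from $s$. So for
$g\in B(\eta_\nu)\cap N$ there is a path of length $5$ from the vertex
$gA_{5-j}(s)$ through $g$ to $\eta_\nu$. Such a path is unique, and therefore
$\pi$ is injective on $B(\eta_\nu)\cap N$.

The set $B_\nu=B(\eta_\nu)\cap N\cap\pi^{-1}(K)$ is compact, and it contains
$h_\nu$. On it $\pi$ is uniformly close to the identity, so it lies in the
interior of $N$. By invariance of domain $\pi(B_\nu)$ is open in $K$. It is
also closed and nonempty, so it equals $K$. We take for $\iota_\nu$ the inverse
of $\pi|_{B_\nu}$.

\step{Step 3. The limit is well defined for $k=4$ and $5$.}
Take two shortest paths to $\xi$, with vertices $\eta_j$ and $\eta'_j$ of depth
$j$. Let their initial points and directions tend to $(h,t)$ and $(h',t')$.

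Suppose that $t\neq t'$. The map $(g,g')\mapsto g'^{-1}g$ is a homeomorphism of
$hA_3(t)\times h'A_2(t')$ onto $H$, because $V=V_2(t)\oplus V_2(t')$. Apply
($*$) to the maps $\iota'_\nu(g')^{-1}\iota_\nu(g)$, where $\iota_\nu$ and
$\iota'_\nu$ are given by step 2 for $\eta_3$ and $\eta'_2$. We obtain a
bounded family in $H$ at distance $3$ from $\eta_3$ and at distance $2$ from
$\eta_2'$. By step 1 the two first directions tend to $t$ and $t'$, so they are
different. Thus a path of length $5$ joins $\eta_3$ to $\eta'_2$ through a
vertex of depth $0$. But the walk between them through $\xi$ has length
$2k-5\leq5$ and has no such vertex. This contradiction shows that $t=t'$, and
settles the case $k=5$.

Let $k=4$, and suppose that $h^{-1}h'\notin A_4(t)$. Consider the map
\[
 \Phi(g,r,c,c')=g\cdot c\gamma(r)\cdot c'\gamma(t),
 \qquad g\in hA_2(t),\quad r\neq t,\quad c\neq0,\quad c'\in\R .
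\]
By \eqref{e.dec} it takes the value $h'$, in a suitable chart. It is injective,
since $(g,r,c)$ is determined by the path of length $5$ from the vertex
$hA_2(t)$ to the line $\Phi\,A_1(t)$. Now replace $g$ by $\iota_\nu(g)$, with
$\iota_\nu$ given by step 2 for $\eta_2$, and replace $\gamma(t)$ by
$\gamma(t'_\nu)$, where $t'_\nu$ is the direction of $\eta_1'$. By ($*$) the
perturbed map takes the value $\eta'_0$ near a fixed preimage of $h'$.

This gives a path of length $5$ from $\eta_2$ to $\eta_1'$. It passes through
the bounded family $\iota_\nu(g)$, where it turns from a direction tending to
$t$ to a direction bounded away from $t$. The walk from $\eta_2$ to $\eta'_1$
through $\xi$ also has length $5$, and has no vertex of depth $0$. This is
again a contradiction. So \eqref{e.limit} is well defined.

\step{Step 4. Limits and incidence.}
The limit of a constant family is the vertex itself. The depths of adjacent
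families differ by exactly one, and a shortest path to the family of smaller
depth extends to a shortest path to the other. Hence \emph{adjacent families
have adjacent limits}.

Conversely, \emph{every neighbour $x'$ of $x=\lim\xi$ is the limit of a family
of neighbours of $\xi$}. To see this, extend $x,x'$ to a path of length $5$
ending at a vertex $y$, and join $\xi$ to $y$ by walks of length at most $5$.
Their limit is a walk of length at most $5$ from $x$ to $y$, so it is the given
path.

\step{Step 5. The topology.}
Call a set $O$ of vertices open if every family with $\lim\xi\in O$ lies in $O$
for almost all indices. This defines a topology, in which the points and the
lines form open sets. Every family converges to $\lim\xi$, so the topology is
compact. By step 4 the following sets are open:
\begin{itemize}
\item[i)] the open subsets of $H$;
\item[ii)] the sets $\{y:\ d(y,K)\geq k\}$, for compact $K\subset H$;
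\item[iii)] for open $U\subset H\times C$ and $k\geq1$, the set $O_k(U)$ of
ends of walks of length $k$ which begin with $g,\,gA_1(t)$ for some
$(g,t)\in U$.
\end{itemize}
For ii) one passes to the limit of a walk, and for iii) one lifts a walk edge
by edge.

Let $\xi$ converge in this topology to a vertex $x$ of level $k$. We show that
$x=\lim\xi$. For $k=0$ this follows from i). By ii) the depth of $\xi$ is at
least $k$, which settles $k=6$. In the other cases write $x=gA_k(t)$. The
family $\xi$ lies in $O_k(U)$ for every relatively compact neighbourhood $U$ of
$(g,t)$. So its depth is $k$, and $\lim\xi=g'A_k(t')$ for some
$(g',t')\in\overline U$. As $U$ is arbitrary and cosets are closed,
$\lim\xi=x$.

Limits along ultrafilters are thus unique, and the topology is Hausdorff.
Incidence is closed by step 4.

\step{Step 6. Panels.}
By \eqref{e.limit}, the panel of $g\in H$ is a continuous injective image of
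$C$. The panel of a line $gA_1(t)$ is the one-point compactification of this
coset, the added point being $gA_2(t)$. So both are circles.

Every vertex is at distance $6$ from a vertex of level $0$ or $1$: descend to
$H$ and continue along steps of weight $1$. For two vertices at distance $6$,
the relation $d\leq4$ is a bijection between their panels. Its graph is closed,
so it is a homeomorphism. Hence all panels are circles. Any two points, and any
two lines, are linked by a chain of panels, so both spaces are connected. \qed

\section{The equivalence problem}\label{s.iso}

\subsection{Isomorphisms}
Isomorphisms below send points to points. They are not assumed to be
continuous.

\begin{theorem}\label{t.iso}\hfill
\begin{itemize}
\item[i)] If $\varphi$ is linear, then $\Gamma_\varphi$ is the hexagon of the
split real group $G_2$.
\item[ii)] If $\varphi$ is not linear, then every automorphism of
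$\Gamma_\varphi$ fixes $o$, and $\Gamma_\varphi$ is not Moufang. Its
automorphism group is the semidirect product of $H$ and the group of
equivalences of $\C_\varphi$ with itself.
\item[iii)] The hexagons $\Gamma_\varphi$ and $\Gamma_\psi$ are isomorphic if
and only if $\C_\varphi$ and $\C_\psi$ are equivalent.
\end{itemize}
\end{theorem}

Part i) is the known description of the classical hexagon \cite{Ka,BL}. Indeed,
for $\varphi(t)=t$ we get the twisted cubic
$\gamma(t)=(1,t,-\frac16t^3,\frac12t^2)$. The group $H$ is then the unipotent
radical of the contact parabolic subgroup of $G_2$, and the $A_k(t)$ are
products of consecutive root groups. The other parts do not depend on i).

\subsection{Proof of theorem \ref{t.iso}}\hfill

\step{Step 1. Isomorphisms which fix $o$.}
We show that an isomorphism $\Theta\colon\Gamma_\varphi\to\Gamma_\psi$ with
$\Theta(o)=o$ is an equivalence followed by a translation. We may assume that
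$\Theta(e)=e$. The map $\Theta$ preserves levels and induces a bijection
$t\mapsto\tilde t$ of directions. On $H$ it sends cosets of $A_k(t)$ to cosets
of $A_k(\tilde t)$. The centre of $H$ is $A_3(s)\cap A_3(t)$ for $s\neq t$, so
$\Theta$ induces a bijection $T$ of $V$. It sends lines parallel to $V_1(t)$ to
lines parallel to $V_1(\tilde t)$.

In particular $T$ preserves parallelograms with sides in $V_1(t)$ and $V_1(s)$.
For $v\in V_1(t)$ the difference $T(u+v)-T(u)$ is therefore unchanged when $u$
moves along $V_1(s)$, $s\neq t$. These lines span $V$, so $T$ is additive.

Any four of the lines $V_1(t)$ are independent. Choose a basis of $V$ which
lies on four of them and whose sum lies on a fifth. In this basis and its
image, $T$ applies one additive bijection $\tau$ of $\R$ to each coordinate,
with $\tau(1)=1$. If a line $V_1(t)$ contains a vector $(1,c,\dots)$, then
$\tau(\lambda c)=\tau(\lambda)\tau(c)$ for all $\lambda$. These numbers $c$
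fill an interval, and hence generate $\R$ additively. So $\tau$ is a field
automorphism of $\R$, that is the identity, and $T$ is linear.

Next, $T$ sends $V_1(t)^\perp$ to $V_1(\tilde t)^\perp$. Every $V_1(t)$ is
therefore an eigenline of the endomorphism which expresses $T^*\omega$ in terms
of $\omega$. This endomorphism must be scalar, so $T$ is an equivalence. The
isomorphism induced by $T$ agrees with $\Theta$ along every chain of steps of
weight $1$ from $e$. Such chains reach all of $H$, so the two isomorphisms
coincide.

\step{Step 2. Other positions of $o$.}
Suppose that an isomorphism $\Gamma_\psi\to\Gamma_\varphi$ sends $o$ to a point
$x\neq o$. We show that $\varphi$ is linear.

The isomorphism transports $H$ to a group $H'$ of automorphisms of
$\Gamma_\varphi$ which fix $x$. Recall that $A_{k-1}(t)$ is normal in $A_k(t)$.
So if $1\leq d(x,y)\leq5$, the stabilizer of $y$ in $H'$ induces a simply
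transitive group on those neighbours of $y$ which are farther from $x$.

If $d(x,o)\geq4$, apply this to a line $y$ through $o$ with
$d(x,y)=d(x,o)-1$. It gives an automorphism which moves $o$ to another point of
$y$. We use this automorphism in place of the given isomorphism, and may thus
assume that $d(x,o)=2$. By lemma \ref{l.chart} ii) and iii), we may also assume
that the line joining $o$ and $x$ has direction $\infty$.

Now take $y=o$. We get a group of automorphisms fixing $o$ which induces a
simply transitive group on the directions $t\in\R$. By step 1 and lemma
\ref{l.chart} i), its elements act by $t\mapsto c_1t+c_2$, with
\[
 \varphi(c_1t+c_2)=c_3\varphi(t)+c_4 .
\]
A nontrivial one has no fixed point in $\R$, and neither has its conjugate by
$\varphi$. So $c_1=c_3=1$. By transitivity, $\varphi(t+c_2)-\varphi(t)$ is
independent of $t$ for every $c_2$. Hence $\varphi$ is linear.

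\step{Step 3. Conclusion.}
If $\varphi$ is not linear, then every isomorphism onto $\Gamma_\varphi$ sends
$o$ to $o$, and step 1 describes it. This gives ii), since a Moufang hexagon is
transitive on points. It also gives iii) unless both functions are linear, and
that case is lemma \ref{l.chart} iii). \qed

\medskip
By lemma \ref{l.chart}, the functions equivalent to a given $\varphi$ are
obtained by choosing the parameter $t_0$ that goes to $\infty$ and the
constants $c_1,c_2,c_3$. They form at most a four-parameter family.

\begin{example}
Let $\varphi_m(t)=t|t|^{m-1}$ with $m>0$, $m\neq1$. Up to scale, its Monge
equation is $z'=|y''|^{1+1/m}$. Call a parameter \emph{regular} if, in a chart
where it is finite, the function defining the curve is a $C^1$ diffeomorphism
near it. By \eqref{e.aff} and \eqref{e.kappa} this does not depend on the
chart. By homogeneity, the map of lemma \ref{l.chart} ii) turns $\varphi_m$
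into a multiple of itself. So the non-regular parameters are exactly $0$ and
$\infty$, and they can be exchanged.

It follows from \eqref{e.aff} that the hexagons $\Gamma_{\varphi_m}$ are
pairwise non-isomorphic. Their automorphism groups have dimension $7$, coming
from $H$, the dilations and the maps $t\mapsto ct$. This is also the largest
dimension of the symmetry algebra of a non-flat Monge equation of this order
with nondegenerate $F$ \cite{Ca}. For $m=3$ the curve is
$\gamma(t)=(1,t,-\frac3{20}t^5,\frac14t^4)$, and the hexagon is semialgebraic.
\end{example}

\subsection{Hexagons from surface groups}
Following F.~Labourie \cite{La}, call a closed curve of flags \emph{Frenet} if
it is continuous and has two properties. First, the sums $\sum V_{k_i}(t_i)$
with distinct $t_i$ and $k=\sum k_i\leq4$ are direct. Second, such a sum tends
to $V_k(t)$ when all $t_i$ tend to $t$.

\begin{proposition}\label{p.frenet}
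Every Frenet curve of flags is carried to some $\C_\varphi$ by a conformally
symplectic map.
\end{proposition}

\begin{proof}
Move one of its flags to the standard flag at $\infty$. The others are points
$(t,M)$ of $J^2$. The coordinate $t$ is injective by the first property and
tends to infinity at both ends by the second, so it can serve as the parameter.
We arrange that $M(0)=0$. Continuity at $\infty$ gives $M(t)^{-1}\to0$.

Put $\beta(t)=M(t)a(t)$ and $\varphi=M_{22}$. Convergence of the secants to
$V_2(t)$ says that $\beta'=(M_{12},\varphi)$. A hyperplane through
$V_1(\infty)$ contains at most two other lines $V_1(t)$, so the graph of
$\beta_2$ meets each straight line at most twice. Hence $\varphi=\beta_2'$ is
strictly monotone. After the map $(\alpha,\beta)\mapsto(\alpha,-\beta)$, if
necessary, it is increasing.

The relations $\beta=Ma$ and $\beta'=(M_{12},\varphi)$, with $M(0)=0$,
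determine $M$ from $\varphi$. So $M=\int_0^tnn^T\der\varphi$. This matrix is
definite and its inverse tends to zero, so $\varphi$ is unbounded at both ends.
\end{proof}

Labourie \cite{La} proved that every Hitchin representation of a closed surface
group in $PSL(4,\R)$ preserves a Frenet curve. For a representation in
$PSp(4,\R)$ the flags of this curve are flags in our sense, because this holds
at the dense set of attracting fixed points. The curve is a twisted cubic
exactly when the representation is Fuchsian. We obtain the following.

\begin{corollary}
Every Hitchin representation in $PSp(4,\R)$ defines a compact connected
generalized hexagon, on which the preimage of the surface group in $Sp(4,\R)$
acts by automorphisms. The hexagon is Moufang if and only if the representation
is Fuchsian.
\end{corollary}

\end{document}
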